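\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3.5cm,vmargin=2.5cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{remnonum}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\val}{val}

\begin{document}

\title{Hofer's metric on Lagrangian spheres in $S^2\times S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the space of Lagrangian spheres in the monotone $S^2\times S^2$ has infinite diameter in Hofer's metric, which settles the analogue of the equator problem for the quadric surface. In fact this space contains a bi-Lipschitz copy of $C^\infty_c(0,1)$ with the uniform norm. The lower bounds come from Hofer-Lipschitz quasimorphisms on $\Ham(S^2\times S^2)$ that vanish on every map with a periodic Lagrangian sphere.
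\end{abstract}

\maketitle

\section{Introduction and results}

Let $M=S^2\times S^2$, where $S^2\subset\RR^3$ is the unit sphere, and let $\omega$ be the sum of the two round area forms, scaled so that each factor has area one. We write $\osc H=\max H-\min H$. Hofer's norm of $\phi\in\Ham(M)$ is
\[
  \|\phi\|=\inf\left\{\int_0^1\osc H_t\,\mathrm{d}t \;\Big|\; H \text{ generates } \phi\right\}.
\]
Let $\LL$ be the set of embedded Lagrangian spheres in $M$. By a theorem of Hind~\cite{Hin}, it is the orbit of the antidiagonal $L_0=\{(p,-p)\}$ under $\Ham(M)$. The formula
\[
  d(L,L')=\inf\{\|\phi\| \;\big|\; \phi\in\Ham(M),\ \phi(L)=L'\}
\]
defines an invariant metric on $\LL$ (see~\cite{Che}).

\medskip

We ask whether $(\LL,d)$ is bounded. The pair $(M,L_0)$ is a complex quadric surface together with its real sphere. For the quadric curve the same question is the equator problem \cite[Problem 32]{MS}. Polterovich and Shelukhin~\cite{PS} recently solved it using braids and Floer theory in a symmetric product of $S^2$. Infinite Hofer diameter is also known for diameters of a disk~\cite{Kh09} and their analogues in balls~\cite{Sey}, for various examples detected by the boundary depth~\cite{Ush,Daw}, and for Clifford tori~\cite{Zap}.

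As far as we know, the case of $\LL$ has remained open, and the familiar lower bounds do not decide it. The spectral distance and the boundary depth are bounded on $\LL$ by~\cite{KS}. The quasimorphisms on $\Ham(M)$ exhibited in~\cite{ElP} and~\cite{FOOO19} are told apart by tori disjoint from $L_0$, so they stay independent on the stabilizer of $L_0$.

\begin{thm}\label{T:flats}
For every $L\in\LL$ there is a map $\Phi:C^\infty_c(0,1)\to\LL$ with $\Phi(0)=L$ and
\[
  \max|F-G|\;\le\; d\big(\Phi(F),\Phi(G)\big)\;\le\;\osc(F-G).
\]
In particular:
\begin{itemize}
  \item $\LL$ has infinite diameter and contains an isometric copy of $\RR$,
  \item every separable metric space embeds quasi-isometrically into $\LL$.
\end{itemize}
\end{thm}

This is a consequence of the following statement about the group.

\begin{thm}\label{T:quas}
There are a homomorphism $C^\infty_c(0,1)\to\Ham(M)$, $F\mapsto\phi_F$, with $\|\phi_F\|\le\osc F$, and homogeneous quasimorphisms $q_s:\Ham(M)\to\RR$, $0<s<1$, such that:
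\begin{itemize}
  \item $|q_s(\phi)-q_s(\psi)|\le\|\phi\psi^{-1}\|$ for all $\phi,\psi$,
  \item $q_s(\phi)=0$ whenever $\phi^n(L)=L$ for some $n\ge1$ and some $L\in\LL$,
  \item $q_s(\phi_F)=F(s)$.
\end{itemize}
\end{thm}

To deduce Theorem~\ref{T:flats}, put $\Phi(F)=\phi_F(L)$. If $g(L)=\phi(L)$, then $g^{-1}\phi$ preserves $L$, so $|q_s(\phi)|=|q_s(\phi)-q_s(g^{-1}\phi)|\le\|g\|$. Therefore
\[
  |F(s)-G(s)|=|q_s(\phi_{F-G})|\le d\big(L,\phi_{F-G}(L)\big)=d\big(\Phi(G),\Phi(F)\big)\le\osc(F-G).
\]
When $F\ge0$ and $\max F=1$, the two bounds coincide along $t\mapsto\Phi(tF)$, which is thus an isometric line. Finally, a separable metric space embeds isometrically into $C[\frac13,\frac23]$ by the Banach--Mazur theorem. That space embeds isometrically into the uniform closure of $C_c^\infty(0,1)$, and approximation by smooth functions gives the last claim.

\medskip

Estimating a Lagrangian Hofer distance by a quasimorphism that vanishes on the stabilizer is a method of Khanevsky~\cite{Kh09}. We also use a technique from~\cite{Kh14}: subtract two pullbacks of one Calabi quasimorphism~\cite{EP03}, taken along maps that become conjugate on the subgroup to be killed. Our two maps are the identity and the swap $\sigma(p,p')=(p',p)$. Away from $L_0$ the swap agrees with a Hamiltonian diffeomorphism. It follows that $\mu(\phi)-\mu(\sigma\phi\sigma)$ vanishes on the stabilizer of $L_0$ for every Hofer-continuous homogeneous quasimorphism $\mu$.

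The main task is to find a $\mu$ which is not $\sigma$-invariant. We look among the bulk-deformed quasimorphisms of Fukaya, Oh, Ohta and Ono~\cite{FOOO19}. Those we use depend on a parameter $r$, which $\sigma$ sends to $1/r$. Three mutations of the Clifford torus produce one of Vianna's tori~\cite{Via}. A critical point of its deformed disk potential has a coordinate that vanishes at the roots of a cubic polynomial in $r$, and this set of roots is not preserved by $r\mapsto1/r$. For $r$ near a root, the quasimorphisms for $r$ and for $1/r$ turn out to have disjoint superheavy tori.

\bigskip

The torus and its critical point are found in Section~\ref{S:torus}, using the theory of mutations of Pascaleff and Tonkonog~\cite{PT}. Section~\ref{S:qm} contains the proof of Theorem~\ref{T:quas}. In Section~\ref{S:disc} we give some further consequences and point out where the argument stops.

\section{An asymmetric torus}\label{S:torus}

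Let $a,b\in H^2(M;\ZZ)$ be the pullbacks of the area classes of the two factors, so that $[\omega]=a+b$ and $c_1(M)=2(a+b)$. The class of a Lagrangian torus $K\subset M$ has zero area and zero square, hence vanishes. Thus $b$ has a lift $\tilde b\in H^2(M,K;\ZZ)$. Any other lift has the form $\beta\mapsto\tilde b(\beta)+\eta(\partial\beta)$ with $\eta\in H^1(K;\ZZ)$.

Suppose that $K$ is monotone, that is, $\omega=\mm/4$ on $H_2(M,K)$, where $\mm$ is the Maslov class. Give $K$ the standard spin structure. For $\mm(\beta)=2$, let $n_\beta$ be the algebraic number of holomorphic disks in class $\beta$ whose boundary passes through a generic point of $K$. This number is the same for all regular $\omega$-tame almost complex structures. We use the disk potential with an extra variable $\lambda$:
\[
  W_K=\sum_{\mm(\beta)=2}n_\beta\,\lambda^{\tilde b(\beta)}z^{\partial\beta}\;\in\;\ZZ[\lambda^{\pm1}][H_1(K;\ZZ)].
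\]
Once a basis of $H_1(K;\ZZ)$ is chosen, we write $z^{(k,l)}=x^ky^l$. Critical points are always taken with respect to $x,y$. Put
\[
  P_0(r)=r^3+5r^2+6r+1,\qquad P_1(r)=r^3+6r^2+5r+1,\qquad Q(r)=r^2+3r+1.
\]

\begin{prop}\label{P:torus}
There are a monotone Lagrangian torus $K\subset M$, a lift $\tilde b$, a basis of $H_1(K;\ZZ)$ and a polynomial $P\in\{P_0,P_1\}$ with the following property. Over the field $\CC(r)$, with $\lambda=r^2$, the point
\begin{equation}\label{eq:crit}
  x=\frac{P(r)}{Q(r)},\qquad y=\frac{r}{Q(r)^2}
\end{equation}
is a critical point of $W_K$, and at this point
\begin{equation}\label{eq:values}
  W_K=2(1+r),\qquad \lambda\,\partial_\lambda W_K=r.
\end{equation}
\end{prop}

\subsection{Mutations}

A \emph{Lagrangian seed} consists of a monotone Lagrangian torus $K$ and embedded Lagrangian disks $D_1,\dots,D_n$. The disks are attached cleanly to $K$ along noncontractible curves in minimal position, and their interiors miss $K$ and each other. Orient $K$ and denote the intersection form on $H_1(K;\ZZ)$ by $\langle\cdot,\cdot\rangle$. The side from which $D_i$ approaches $K$ orients $\partial D_i$, and we call $v_i=[\partial D_i]$ the \emph{vectors} of the seed.

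We need the following results of \cite[Section 4]{PT}, which build on~\cite{STW} and on a Floer homology computation of Seidel \cite[Section 11]{Sei13}. For each disk $D=D_k$, with vector $v=v_k$, there are a mutated seed $(K';D'_1,\dots,D'_n)$ and an identification $H_1(K';\ZZ)=H_1(K;\ZZ)$ such that:
\begin{enumerate}
  \item[(M1)] The new vectors are $v'_k=-v$ and $v'_i=v_i+\max(0,\langle v,v_i\rangle)\,v$ for $i\ne k$.
  \item[(M2)] $K$ and $K'$ are exact in a Liouville domain $U\subset M$ which deformation retracts to $K\cup D$.
  \item[(M3)] Let $\xi,\xi'$ be $\CC^*$-local systems on $K,K'$ with $\xi'(v)\ne-1$ and
  \[
    \xi(m)=\xi'(m)\big(1+\xi'(v)\big)^{\langle v,m\rangle}\quad\text{for all } m\in H_1(K;\ZZ).
  \]
  Then the Floer homology of $(K,\xi)$ and $(K',\xi')$, computed inside $U$, is nonzero.
\end{enumerate}

For $\lambda=1$ the next lemma is the wall-crossing formula of~\cite{PT}. We adapt their argument so that it keeps track of $\lambda$.

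\begin{lem}\label{L:wall}
For every lift of $b$ for $K$ there are a lift for $K'$ and an integer $j$ such that $W_{K'}$ is obtained from $W_K$ by the substitution
\[
  z^m\mapsto z^m\big(1+\lambda^jz^v\big)^{\langle v,m\rangle}.
\]
\end{lem}

\begin{proof}
By (M2), $H_1(U;\ZZ)=\ZZ$ and $H_2(U;\ZZ)$ is generated by $[K]$. So $b$ vanishes on $U$ and lifts to a class $\hat b\in H^2(M,U;\ZZ)$. It is enough to prove the formula with $j=0$ for the two lifts induced by $\hat b$. Indeed, changing both of them by the same $\eta$ multiplies each $z^m$ by $\lambda^{\eta(m)}$, which gives the formula with $j=\eta(v)$.

Let $\alpha$ be the Liouville form of $U$. For $u\in H_2(M,U)$ put
\[
  k(u)=2\left(\int_u\omega-\int_{\partial u}\alpha\right).
\]
The map $H_2(M,K)\to H_2(M,U)$ is onto because $H_1(U,K)=0$. As $K$ is exact, $k$ pulls back to $\mm/2$. Hence $k$ takes integer values. It equals $1$ on disks of Maslov index two with boundary on $K$ or on $K'$.

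Fix a collar $C\subset U$ of $\partial U$ and an almost complex structure of contact type on $C$. All almost complex structures below extend this one. By the monotonicity lemma there is $\delta\in(0,\frac12)$ such that a connected holomorphic curve with boundary in $U\setminus C$ and area less than $\delta$ lies in $U$. Make $K'$ transverse to $K$, and then move both tori by the negative Liouville flow. These isotopies are exact, so they preserve the potentials and (M3). After a long enough time both tori lie in $U\setminus C$ and the actions of their intersection points differ by less than $\delta$. Every Floer strip $u$ in $M$ for the pair $K,K'$ then satisfies
\[
  \left|\int_u\omega-\frac{k(u)}2\right|<\delta .
\]
Its area is positive, so $k(u)\ge0$. If $k(u)=0$, then $u$ has area less than $\delta$ and lies in $U$. Conversely, a strip in $U$ has $k(u)=\hat b(u)=0$.

Take $\lambda\in\CC^*$ and $\xi,\xi'$ as in (M3). Let $d_k$ count the rigid strips $u$ in $M$ with $k(u)=k$, weighted by their holonomies and by $\lambda^{\hat b(u)}$. We have shown that $d_0$ is the Floer differential in $U$. Oh's formula for the square of the differential of a monotone pair~\cite{Oh} gives, for a formal variable $\hbar$,
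\[
  \Big(\sum_{k\ge0}\hbar^kd_k\Big)^2=\pm\,\hbar\,\big(W_K(\xi)-W_{K'}(\xi')\big)\cdot\mathrm{id}.
\]
The weights $\hbar^{k(u)}\lambda^{\hat b(u)}$ are allowed in this formula because the class in $H_2(M,U)$ is constant along each one-dimensional moduli space and additive under breaking and bubbling. The coefficient of $\hbar$ reads
\[
  d_0d_1+d_1d_0=\pm\big(W_K(\xi)-W_{K'}(\xi')\big)\cdot\mathrm{id}.
\]
The homology of $d_0$ is nonzero by (M3), so $W_K(\xi)=W_{K'}(\xi')$. This holds for all $\lambda$ and all $\xi'$ with $\xi'(v)\neq-1$, which proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{P:torus}}

Identify each factor of $M$ with $\CC\cup\{\infty\}$ and let $K_0=\{|w_1|=|w_2|=1\}$ be the Clifford torus. Its disks of Maslov index two are the hemispheres in the two factors. Lifting $b$ by the intersection number with $\{w_2=\infty\}$, we get the potential $z_1+z_1^{-1}+z_2+\lambda z_2^{-1}$. In the variables $x=z_1$ and $y_1=z_2/z_1$ it becomes
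\[
  W_0=x(1+y_1)+\frac{1+\lambda/y_1}{x}.
\]
The torus $K_0$ cuts each of the Lagrangian spheres $\{w_2=\bar w_1\}$ and $\{w_2=1/\bar w_1\}$ into two disks. These four disks form the standard seed of $M$, with vectors $\pm(0,1)$ and $\pm(2,1)$. All vectors below are written in the basis given by $x,y_1$, and $K_0$ is oriented so that $\langle\cdot,\cdot\rangle$ is the determinant.

We mutate three times. Each time the result must be a Laurent polynomial, and this restricts the integer $j$ of Lemma~\ref{L:wall}.

\medskip

\underline{Step 1}: mutate along $(0,1)$. The substitution fixes $y_1$ and sends $x$ to $x/(1+\lambda^jy_1)$. The term $x(1+y_1)$ forces $j=0$, so the new potential is
\[
  W_1=x+\frac{(1+y_1)(1+\lambda/y_1)}{x}.
\]
By (M1) the new vectors are $(0,-1)$, $(0,-1)$, $(2,1)$ and $(-2,1)$.

\medskip

\underline{Step 2}: mutate along $(-2,1)$. With $y_2=y_1/x^2$ we have
\[
  W_1=x(1+y_2)+\frac{1+\lambda}{x}+\frac{\lambda}{x^3y_2}.
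\]
The substitution fixes $y_2$ and sends $x$ to $x/(1+\lambda^jy_2)$. Again $j=0$, and
\[
  W_2=x+\frac{(1+\lambda)(1+y_2)}{x}+\frac{\lambda(1+y_2)^3}{x^3y_2}.
\]
The two vectors $(0,-1)$ become $(0,-1)+2(-2,1)=(-4,1)$.

\medskip

\underline{Step 3}: mutate along one of the two disks with vector $(-4,1)$, and call the resulting torus $K$. With $y=y_2/x^2$ we have
\[
  W_2=x(1+y)(1+\lambda y)+\frac{1+\lambda+3\lambda y}{x}+\frac{3\lambda}{x^3}+\frac{\lambda}{x^5y}.
\]
The potential $W_K$ is obtained by fixing $y$ and sending $x$ to $x/(1+\lambda^jy)$. This time $j\in\{0,1\}$, and we set $P=P_j$.

\medskip

\underline{Step 4}: follow a critical point. Put $\lambda=r^2$. The point $(x,y_1)=(1,r)$ is critical for $W_0$, with value $2(1+r)$. Inverting the first two substitutions, we obtain the critical points
\[
  (x,y_2)=\left(1+r,\ \frac{r}{(1+r)^2}\right)\ \text{ of } W_1,
  \qquad
  (x,y)=\left(\frac{Q}{1+r},\ \frac{r}{Q^2}\right)\ \text{ of } W_2 .
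\]
Here we used $1+r/(1+r)^2=Q/(1+r)^2$. Inverting the third substitution multiplies $x$ by
\[
  1+\lambda^jy=\frac{Q^2+r^{2j+1}}{Q^2}=\frac{(1+r)P_j}{Q^2},
\]
where the last equality follows from $Q^2=r^4+6r^3+11r^2+6r+1$. None of the three factors vanishes in $\CC(r)$, so each substitution is a local isomorphism at the point in question. Thus \eqref{eq:crit} is a critical point of $W_K$ with value $2(1+r)$. Differentiating this value with respect to $r$ gives $2r\,\partial_\lambda W_K=2$, which completes the proof of \eqref{eq:values}. \qed

\begin{remnonum}
The cubics $P_0$ and $P_1$ do not vanish at $\pm1$, so they are irreducible over $\QQ$. They are distinct and satisfy $r^3P_0(1/r)=P_1(r)$, while $r^2Q(1/r)=Q(r)$. Hence any root $r_0\in\CC$ of $P$ is nonzero and satisfies
\begin{equation}\label{eq:root}
  P'(r_0)\ne0,\qquad Q(r_0)\ne0,\qquad P(1/r_0)\ne0,\qquad Q(1/r_0)\ne0.
\end{equation}
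Nothing else about $P$ will be used, so the value of $j$ in Step 3 does not matter.
\end{remnonum}

\section{Construction of quasimorphisms $q_s$}\label{S:qm}

A real function $\mu$ on a group is a \emph{homogeneous quasimorphism} if $\mu(\phi\psi)-\mu(\phi)-\mu(\psi)$ is bounded and $\mu(\phi^n)=n\mu(\phi)$ for all $n\in\ZZ$. Such a function is constant on conjugacy classes and additive on commuting pairs.

Let $\Lambda$ be the Novikov field of series $\sum c_iT^{\kappa_i}$ with $c_i\in\CC$, $\kappa_i\in\RR$ and $\kappa_i\to\infty$. The valuation $\val$ of a series is its smallest exponent, and $\Lambda_0=\{\val\ge0\}$. The exponential maps $\Lambda_0$ onto $\{\val=0\}$.

Fix the data of Proposition~\ref{P:torus}. On a Weinstein neighborhood of $K$ choose action coordinates $I=(I_1,I_2)$ with $K=\{I=0\}$. We normalize them so that moving the boundary of a class $\beta$ with $\partial\beta=(k,l)$ to the torus at level $I$ adds $kI_1+lI_2$ to its area. Put $K(s)=\{I=(s,0)\}$. We denote the time-one map of a Hamiltonian $H$ by $\psi_H$.

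\begin{prop}\label{P:quas}
There are $\varepsilon>0$ and homogeneous quasimorphisms $\mu_h:\Ham(M)\to\RR$, indexed by $h\in\Lambda_0$, with the following properties.
\begin{enumerate}
  \item If $H_t$ and $H'_t$ have mean zero for all $t$, then
  \[
    \int_0^1\min(H_t-H'_t)\,\mathrm{d}t\le\mu_h(\psi_H)-\mu_h(\psi_{H'})\le\int_0^1\max(H_t-H'_t)\,\mathrm{d}t.
  \]
  \item $\mu_h(\sigma\phi\sigma)=\mu_{-h}(\phi)$.
  \item Suppose that $\val Q(e^h)=0$ and $\val P(e^h)=s\in[0,\varepsilon)$. If $H$ is autonomous and constant on $K(s)$, then
  \[
    \mu_h(\psi_H)=H|_{K(s)}-\operatorname{mean}(H).
  \]
\end{enumerate}
\end{prop}

\begin{lem}\label{L:stab}
Let $\mu$ be a Hofer-continuous homogeneous quasimorphism on $\Ham(M)$. If $\phi\in\Ham(M)$ satisfies $\phi(L_0)=L_0$, then $\mu(\sigma\phi\sigma)=\mu(\phi)$.
\end{lem}

We first derive Theorem~\ref{T:quas} from these two statements.

\begin{proof}[Proof of Theorem~\ref{T:quas}]
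Choose a root $r_0\in\CC$ of $P$ and a value of $\log r_0$. For $0<s<1$ define
\[
  h(s)=\log r_0+T^{\varepsilon s},\qquad q_s=\mu_{h(s)}-\mu_{-h(s)}.
\]
Let $H$ and $H'$ be Hamiltonians of mean zero generating $\psi^{-1}\phi$ and $\psi$, respectively. Then $H'_t+H_t\circ(\psi^t_{H'})^{-1}$ generates $\phi$. By (1), the number $\mu_h(\phi)-\mu_h(\psi)$ lies in the interval
\[
  \left[\int_0^1\min H_t\,\mathrm{d}t,\ \int_0^1\max H_t\,\mathrm{d}t\right],
\]
which contains $0$ and does not depend on $h$. So every $\mu_h$, and every difference of two of them, is $1$-Lipschitz in Hofer's metric.

By (2) and Lemma~\ref{L:stab}, $q_s$ vanishes on the stabilizer of $L_0$. The stabilizer of any $L\in\LL$ is conjugate to it. Together with homogeneity, this gives the second property of $q_s$.

By \eqref{eq:root}, the series $P(e^{h(s)})=r_0P'(r_0)T^{\varepsilon s}+\cdots$ has valuation $\varepsilon s$, whereas $P(e^{-h(s)})$ and $Q(e^{\pm h(s)})$ have valuation zero. So (3) applies to $\mu_{h(s)}$ with the torus $K(\varepsilon s)$, and to $\mu_{-h(s)}$ with the torus $K$. For an autonomous $H$ which is constant on each of these tori we get
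\begin{equation}\label{eq:diff}
  q_s(\psi_H)=H|_{K(\varepsilon s)}-H|_K .
\end{equation}
We may assume that the Weinstein neighborhood contains $\{|I_1|,|I_2|\le\varepsilon\}$. Take a smooth function $\chi:\RR\to[0,1]$ supported in $(-\varepsilon,\varepsilon)$ with $\chi(0)=1$. Let $\phi_F$ be the time-one map of $F(I_1/\varepsilon)\chi(I_2)$, extended by zero. These functions Poisson commute, so $F\mapsto\phi_F$ is a homomorphism. We have $\|\phi_F\|\le\osc F$, and $q_s(\phi_F)=F(s)$ by \eqref{eq:diff}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:stab}]
Let $\nu(p,p')=|p+p'|$, so that $L_0=\{\nu=0\}$. Suppose first that $\phi$ is the identity on $\{\nu\le\delta\}$ for some $\delta>0$. We use the description of the Dehn twist along $L_0$ from~\cite{Sei08}. Up to sign, $(p+p')/2$ is the moment map of the diagonal action of $SO(3)$. Hence the flow of $\nu/2$ on $M\setminus L_0$ rotates the pair $(p,p')$ about the axis $p+p'$ with period one. Half a turn exchanges $p$ and $p'$.

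Let $\theta$ be the time-one map of a smooth function of $\nu$ which vanishes near $L_0$ and equals $\nu/4$ for $\nu\ge\delta$. Then $\sigma\theta$ is supported in $\{\nu\le\delta\}$, so it commutes with $\phi$. Thus $\sigma\phi\sigma=\theta\phi\theta^{-1}$, and the claim follows from conjugation invariance.

Now let $\phi$ be any element of the stabilizer. Both sides of the claimed equality are Hofer-continuous. It is therefore enough to find $g\in\Ham(M)$ of arbitrarily small norm which coincides with $\phi$ near $L_0$, and to apply the first case to $g^{-1}\phi$.

Identify a neighborhood of $L_0$ with a neighborhood of the zero section of $T^*L_0$, and let $m_t$ be fiberwise multiplication by $t$. The symplectic embeddings $m_t^{-1}\phi\, m_t$, $0<t\le1$, are defined on a fixed small disk bundle and extend smoothly to $t=0$. The limit is symplectic and fiberwise linear, so it is the cotangent lift of $\phi|_{L_0}$. Since $\phi$ acts trivially on homology and $[L_0]\ne0$, the map $\phi|_{L_0}$ preserves orientation. It is isotopic to the identity by Smale's theorem. Lifting this isotopy, we obtain a path of symplectic germs along $L_0$ which preserve $L_0$ and lead from the identity to $\phi$.

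A tubular neighborhood of $L_0$ is simply connected, so the path is generated there by a Hamiltonian $H_t$. Its vector field is tangent to $L_0$, and we may normalize $H_t$ to vanish on $L_0$. Multiply $H_t$ by a cutoff function which equals one near $L_0$ and is supported in a thin tube. The time-one map $g$ of the product has the same germ as $\phi$ along $L_0$, and $\|g\|$ tends to zero with the width of the tube.
\end{proof}

\medskip

It remains to prove Proposition~\ref{P:quas}.

\medskip

\underline{Step I:} the definition of $\mu_h$. For $\bb\in H^2(M;\Lambda_0)$, let $QH_\bb$ be the quantum cohomology ring over $\Lambda$ in which a sphere $S$ has weight $T^{\omega(S)}e^{\bb(S)}$. Spectral invariants $\rho^\bb(\,\cdot\,;e)$ for $0\neq e\in QH_\bb$ are defined on the universal cover of $\Ham(M)$ in~\cite{FOOO19}. If $e$ is the unit of a direct factor isomorphic to $\Lambda$, then
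\[
  \mu^\bb_e(\tilde\phi)=-\lim_{n\to\infty}\frac{\rho^\bb(\tilde\phi^n;e)}{n}
\]
is a homogeneous quasimorphism \cite[Theorem 1.1]{FOOO19}. We have dropped the volume factor used there. The standard continuity estimate for spectral invariants gives the inequalities in (1) for $\mu^\bb_e$. The group $\pi_1(\Ham(M))$ is finite~\cite{Gro}, so $\mu_e^\bb$ descends to $\Ham(M)$.

Take $\bb=\bb_h=h(b-a)$. Then $a*a=Te^{-h}$, $b*b=Te^{h}$ and $a*b=a\cup b$. The classes
\[
  A=T^{-1/2}e^{h/2}a,\qquad B=T^{-1/2}e^{-h/2}b
\]
have square one, and $QH_\bb$ splits into four copies of $\Lambda$. Two of their units are
\[
  e^+_h=\tfrac14(1+A)*(1+B),\qquad e^-_h=\tfrac14(1-A)*(1-B).
\]
Let $\mu_h$ be the quasimorphism of the pair $(\bb_h,e^+_h)$. We have $\sigma^*\bb_h=\bb_{-h}$ and $\sigma^*e^+_h=e^+_{-h}$, so (2) follows from the naturality of spectral invariants under symplectomorphisms.

\medskip

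\underline{Step II:} the idempotent $e^-_h$ defines the same quasimorphism. Since $c_1(M)$ is divisible by two, the Floer complex of a nondegenerate Hamiltonian is graded by $\ZZ/4$, with $\Lambda$ in degree zero. A bulk class of degree two changes only the weights of the curves that are counted. So the differential is homogeneous, and we can normalize the grading so that the PSS isomorphism with $H^*(M;\Lambda)$ preserves it.

Multiply each generator of degree $k$ by $(\sqrt{-1})^k$. This automorphism preserves the action filtration, the cycles and the boundaries. On homology it is the identity on $H^0\oplus H^4$ and minus the identity on $H^2$, so it exchanges $e_h^+$ and $e_h^-$. Hence these two classes have equal spectral invariants.

\medskip

\underline{Step III:} the input from Lagrangian Floer theory. Let $N\subset M$ be a Lagrangian torus. Let $J$ be a compatible almost complex structure for which all nonconstant holomorphic disks on $N$ have Maslov index at least two, and those of index two are regular. Denote their numbers by $n_\beta$. Given a lift $\tilde\bb\in H^2(M,N;\Lambda_0)$ of $\bb$ and a class $\gamma\in H^1(N;\Lambda_0)$, put
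\[
  w_\beta=n_\beta\,T^{\omega(\beta)}\exp\big(\tilde\bb(\beta)+\gamma(\partial\beta)\big),\qquad \mm(\beta)=2 .
\]
We use the following facts.
\begin{enumerate}
  \item[(F1)] The class $\gamma$ is a weak bounding cochain, with potential $\sum w_\beta$. If $\gamma$ is a critical point of the potential, then $HF(N,\tilde\bb,\gamma)\simeq H^*(N;\Lambda)$, and in particular its unit $1_N$ is nonzero. See \cite[Section 2 and the appendices]{FOOO12}.
  \item[(F2)] The $\Lambda$-linear closed-open map $i^*:QH_\bb\to HF(N,\tilde\bb,\gamma)$ of \cite[Section 17]{FOOO19} sends a class $c$ of degree two, with lift $\tilde c$, to
  \[
    i^*(c)=\Big(\sum\tilde c(\beta)\,w_\beta\Big)\,1_N .
  \]
  Indeed, $i^*(c)$ is defined by disks with an interior marked point constrained by $c$, and a class $\beta$ contributes in degree $2-\mm(\beta)$. Constant disks give $c|_N=0$, so only the index two remains.
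  \item[(F3)] If $e$ is the unit of a factor $\Lambda$ of $QH_\bb$ and $i^*(e)\ne0$, then $N$ is heavy and superheavy in the sense of~\cite{EP09}. That is,
  \[
    \min_NH\le\mu^\bb_e(\psi_H)\le\max_NH
  \]
  for every autonomous $H$ of mean zero. See \cite[Theorem 1.6 and Section 18]{FOOO19}.
\end{enumerate}

\medskip

\underline{Step IV:} the disks on $K(s)$. We apply Fukaya's trick~\cite{Fuk}. Choose a smooth family of diffeomorphisms $f_s$ of $M$, starting at the identity, which translate $I_1$ by $s$ near $K$. Fix a compatible almost complex structure $J_0$. If $\varepsilon$ is small, then $f_s^*J$ tames $\omega$ for all $s\in[0,\varepsilon)$ and all compatible $J$ close to $J_0$.

The map $f_s^{-1}$ identifies the $J$-holomorphic disks on $K(s)$ with the $f_s^*J$-holomorphic disks on the monotone torus $K$. So the nonconstant ones have Maslov index at least two. Those of index two are simple~\cite{Laz}, hence regular for generic $J$, and their numbers $n_\beta$ are those of $K$. Thus Step III applies to $N=K(s)$. On $K(s)$, a class of index two with boundary $(k,l)$ has area $\frac12+ks$.

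The class $\mm$ lifts $2c_1(M)=4(a+b)$, so $\tilde a=\mm/4-\tilde b$ lifts $a$. On classes of index two we have $\tilde a=\frac12-\tilde b$. With $r=e^h$ and $\tilde\bb=h(\tilde b-\tilde a)$, the potential of $K(s)$ is therefore
\[
  \sum w_\beta=T^{1/2}e^{-h/2}\,W_K(x,y),\qquad x=T^se^{\gamma_1},\quad y=e^{\gamma_2},\quad\lambda=r^2,
\]
where $\gamma_1,\gamma_2\in\Lambda_0$ are the coordinates of $\gamma$.

\medskip

\underline{Step V:} the proof of (3). Assume that $\val Q(r)=0$ and $\val P(r)=s\in[0,\varepsilon)$. Then $r$, $P(r)$ and $Q(r)$ are nonzero, so the identities of Proposition~\ref{P:torus} can be evaluated at $r\in\Lambda$. The point \eqref{eq:crit} has $\val x=s$ and $\val y=0$. Hence it comes from a class $\gamma\in H^1(K(s);\Lambda_0)$, which is a critical point of the potential. By (F2) and \eqref{eq:values},
\begin{align*}
  i^*(b)&=T^{1/2}e^{-h/2}\,\lambda\partial_\lambda W_K\cdot1_N=T^{1/2}e^{h/2}\cdot1_N,\\
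  i^*(a)&=T^{1/2}e^{-h/2}\big(\tfrac12W_K-\lambda\partial_\lambda W_K\big)\cdot1_N=T^{1/2}e^{-h/2}\cdot1_N.
\end{align*}
So $i^*(A)=i^*(B)=1_N$. Since $e^+_h-e^-_h=(A+B)/2$, we find
\[
  i^*(e_h^+)-i^*(e_h^-)=1_N,
\]
which is nonzero by (F1). Thus (F3) applies to at least one of $e_h^+$ and $e_h^-$. By Step II both of them define $\mu_h$. Applying (F3) to $H-\operatorname{mean}(H)$ gives (3) and completes the proof of Proposition~\ref{P:quas}. \qed

\section{Discussion}\label{S:disc}

\subsection{Bounded symplectomorphisms}
Lalonde and Polterovich~\cite{LP} call a symplectomorphism $\tau$ \emph{bounded} if $\|\tau\phi\tau^{-1}\phi^{-1}\|$ is bounded as $\phi$ ranges over $\Ham(M)$. Bounded symplectomorphisms form a group which contains $\Ham(M)$. The swap does not belong to it, because
\[
  \|\sigma\phi_F\sigma\phi_F^{-1}\|\ge\big|\mu_{h(s)}(\sigma\phi_F\sigma)-\mu_{h(s)}(\phi_F)\big|=|F(s)|.
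\]
By~\cite{Gro}, every symplectomorphism of $M$ lies in $\Ham(M)$ or in $\sigma\Ham(M)$. So a symplectomorphism of $M$ is bounded if and only if it is Hamiltonian.

\subsection{The cotangent disk bundle}
The complement of the diagonal $\Delta\subset M$ is an open cotangent disk bundle of the round sphere, with zero section $L_0$. Let $\LL'$ be the orbit of $L_0$ under its compactly supported Hamiltonian diffeomorphisms. The spectral distance on $\LL'$ is bounded~\cite{She}, but the Hofer distance is not. As the latter dominates $d$, it suffices to check that $\LL'$ is dense in $(\LL,d)$.

Let $\phi_t$ be the flow of a Hamiltonian $H_t$ on $M$. The surfaces $\phi_t(\Delta)$ are symplectic. Choose functions $G_t$ which vanish on $\phi_t(\Delta)$ and have the same derivatives as $H_t$ in the symplectically orthogonal directions. After a cutoff, $G_t$ is as small as we wish, and its flow $g_t$ satisfies $g_t(\Delta)=\phi_t(\Delta)$. The spheres $g_t^{-1}\phi_t(L_0)$ miss $\Delta$, so the last of them belongs to $\LL'$. Its distance from $\phi_1(L_0)$ is at most $\|g_1\|$.

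\subsection{The quasimorphisms $q_s$}
Every Lagrangian sphere meets each torus $K(\varepsilon s)$, $0<s<1$. Otherwise there would be a function $H$ which equals one on that torus and whose support misses both the sphere and $K$. Then $\psi_H$ would preserve the sphere, while $q_s(\psi_H)=1$ by \eqref{eq:diff}.

Let $R_s$ be the defect of $q_s$. If $\psi$ is a product of $n$ Hamiltonian diffeomorphisms, each with a periodic Lagrangian sphere, then $|q_s(\psi)|\le(n-1)R_s$. Consequently $\phi_F$ lies at Hofer distance at least $|F(s)|-(n-1)R_s$ from all such products.

\subsection{Other Lagrangian surfaces}
Lemma~\ref{L:stab} has a version for a Lagrangian sphere in any symplectic four-manifold, with the Dehn twist in place of $\sigma$. To use it one needs a Hofer-Lipschitz quasimorphism which is not invariant under the twist, and we have constructed these only for $M$. The method says nothing about $\RR P^2\subset\CC P^2$, since every symplectomorphism of $\CC P^2$ is Hamiltonian. We do not know whether that orbit has infinite diameter.

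\begin{thebibliography}{FOOO19}

\bibitem[Che00]{Che} Yu. Chekanov, \emph{Invariant Finsler metrics on the space of Lagrangian embeddings}, Math. Z. 234 (2000), 605--619.

\bibitem[Daw24]{Daw} A. Dawid, \emph{Hofer geometry of $A_3$-configurations}, preprint (2024).

\bibitem[ElP10]{ElP} Y. Eliashberg and L. Polterovich, \emph{Symplectic quasi-states on the quadric surface and Lagrangian submanifolds}, arXiv:1006.2501.

\bibitem[EP03]{EP03} M. Entov and L. Polterovich, \emph{Calabi quasimorphism and quantum homology}, Int. Math. Res. Not. (2003), no. 30, 1635--1676.

\bibitem[EP09]{EP09} M. Entov and L. Polterovich, \emph{Rigid subsets of symplectic manifolds}, Compos. Math. 145 (2009), 773--826.

\bibitem[Fuk10]{Fuk} K. Fukaya, \emph{Cyclic symmetry and adic convergence in Lagrangian Floer theory}, Kyoto J. Math. 50 (2010), 521--590.

\bibitem[FOOO12]{FOOO12} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Toric degeneration and nondisplaceable Lagrangian tori in $S^2\times S^2$}, Int. Math. Res. Not. (2012), no. 13, 2942--2993.

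\bibitem[FOOO19]{FOOO19} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Spectral invariants with bulk, quasi-morphisms and Lagrangian Floer theory}, Mem. Amer. Math. Soc. 260 (2019), no. 1254.

\bibitem[Gro85]{Gro} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985), 307--347.

\bibitem[Hin04]{Hin} R. Hind, \emph{Lagrangian spheres in $S^2\times S^2$}, Geom. Funct. Anal. 14 (2004), 303--318.

\bibitem[Kha09]{Kh09} M. Khanevsky, \emph{Hofer's metric on the space of diameters}, J. Topol. Anal. 1 (2009), 407--416.

\bibitem[Kha14]{Kh14} M. Khanevsky, \emph{Hofer's length spectrum of symplectic surfaces}, arXiv:1411.2219.

\bibitem[KS21]{KS} A. Kislev and E. Shelukhin, \emph{Bounds on spectral norms and barcodes}, Geom. Topol. 25 (2021), 3257--3350.

\bibitem[LP97]{LP} F. Lalonde and L. Polterovich, \emph{Symplectic diffeomorphisms as isometries of Hofer's norm}, Topology 36 (1997), 711--727.

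\bibitem[Laz11]{Laz} L. Lazzarini, \emph{Relative frames on $J$-holomorphic curves}, J. Fixed Point Theory Appl. 9 (2011), 213--256.

\bibitem[MS17]{MS} D. McDuff and D. Salamon, \emph{Introduction to symplectic topology}, third edition, Oxford University Press, 2017.

\bibitem[Oh93]{Oh} Y.-G. Oh, \emph{Floer cohomology of Lagrangian intersections and pseudo-holomorphic disks I}, Comm. Pure Appl. Math. 46 (1993), 949--993; addendum, ibid. 48 (1995), 1299--1302.

\bibitem[PT20]{PT} J. Pascaleff and D. Tonkonog, \emph{The wall-crossing formula and Lagrangian mutations}, Adv. Math. 361 (2020), 106850.

\bibitem[PS26]{PS} L. Polterovich and E. Shelukhin, \emph{The space of equators has infinite Hofer's diameter}, arXiv:2610.31940.

\bibitem[Sei08]{Sei08} P. Seidel, \emph{Lectures on four-dimensional Dehn twists}, Lecture Notes in Math. 1938, Springer, 2008, 231--267.

\bibitem[Sei13]{Sei13} P. Seidel, \emph{Lectures on categorical dynamics and symplectic topology}, lecture notes, 2013.

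\bibitem[Sey13]{Sey} S. Seyfaddini, \emph{Unboundedness of the Lagrangian Hofer distance in the Euclidean ball}, arXiv:1310.1057.

\bibitem[She22]{She} E. Shelukhin, \emph{Viterbo conjecture for Zoll symmetric spaces}, Invent. Math. 230 (2022), 321--373.

\bibitem[STW16]{STW} V. Shende, D. Treumann and H. Williams, \emph{On the combinatorics of exact Lagrangian surfaces}, arXiv:1603.07449.

\bibitem[Ush13]{Ush} M. Usher, \emph{Hofer's metrics and boundary depth}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 57--128.

\bibitem[Via17]{Via} R. Vianna, \emph{Infinitely many monotone Lagrangian tori in del Pezzo surfaces}, Selecta Math. 23 (2017), 1955--1996.

\bibitem[Zap25]{Zap} F. Zapolsky, \emph{On the Lagrangian Hofer geometry of Clifford tori}, arXiv:2508.02501.

\end{thebibliography}

\end{document}
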